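\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Emb}{\mathrm{Emb}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Str}{\mathrm{Str}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\hq}{/\!\!/}

\newtheorem{thi}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pr}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lm}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title{On the homology of groups of real-analytic diffeomorphisms of open manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the stable homology of the groups of real-analytic diffeomorphisms of Euclidean spaces, regarded as discrete groups: for $n\geq 2i+2$, the $i$-th homology group of $\Diff^\omega(\R^n)$ is that of $BO(n)$. More generally, if $M$ is the interior of a compact connected $n$-manifold built from handles of index at most $k$, the discrete group of analytic diffeomorphisms of $M$ has the homology of the topological diffeomorphism group in degrees up to $n/2-k-1$. The proof replaces fragmentation, which is unavailable for analytic maps, by a resolution built from proper actions of products of free groups.
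\end{abstract}

\section*{Introduction}

The homology of diffeomorphism groups made discrete has been studied since the 1970s, when Mather \cite{Mat} and Thurston \cite{Th} related it to Haefliger's classifying spaces for foliations. Segal \cite{Se} and McDuff \cite{Mc} extended the theory to diffeomorphisms of open manifolds with no condition on the support. In particular, Segal proved that the discrete group of smooth diffeomorphisms of $\R^n$ has the homology of the Haefliger space $B\Gamma_n$. The map $B\Gamma_n\to BO(n)$ is $(n+1)$-connected \cite{Ha}, so this group has the homology of $BO(n)$ in degrees up to $n$.

These arguments cut diffeomorphisms into pieces with prescribed supports. An analytic diffeomorphism of a connected manifold which is the identity on an open set is the identity, and it is a long-standing problem to find out what remains of the theory for the discrete group $\Diff^\omega(M)$ of real-analytic diffeomorphisms. For Euclidean spaces we solve it in a stable range.

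\begin{thi}\label{th1}
The natural map
$$H_i(\Diff^\omega(\R^n);\Z)\to H_i(BO(n);\Z)$$
is an isomorphism for $n\geq 2i+2$. In particular these groups satisfy homological stability for the maps $g\mapsto g\times\mathrm{id}_\R$, and
$$\underset{n}{\mathrm{colim}}\;H_*(\Diff^\omega(\R^n);\Z)\simeq H_*(BO;\Z).$$
\end{thi}

\noindent Thus, in this range, a flat bundle with fibre $\R^n$ and analytic holonomy has no characteristic classes other than those of the underlying vector bundle.

The closest earlier results concern closed manifolds and degree one. Herman \cite{He} proved that the identity component of $\Diff^\omega(T^n)$ is simple. Tsuboi \cite{Ts} proved that the identity component is perfect for several classes of closed manifolds with circle actions. In higher degrees some classes, such as the Godbillon--Vey class, are known to be nonzero. Kitano, Mitsumatsu and Morita \cite{KMM1,KMM2} give recent results for the circle and describe how much is still open. To our knowledge, no homology group of degree at least $2$ of a group $\Diff^\omega(M)$ with $\dim M>0$ had been computed.

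Theorem~\ref{th1} is the case $k=0$ of the next statement. We write $\Diff(M)$ for the group of smooth diffeomorphisms with the weak $C^\infty$ topology, and recall that $\Diff(\R^n)\simeq O(n)$. A space is \emph{$d$-acyclic} if it is nonempty and its reduced integral homology vanishes in degrees at most $d$.

\begin{thi}\label{th2}
Let $M$ be a connected analytic $n$-manifold which is diffeomorphic to the interior of a compact manifold built from handles of index at most $k$. Let $d\geq0$ satisfy $2(k+d)+2\leq n$. Then the homotopy fibre of
$$B\Diff^\omega(M)\to B\Diff(M)$$
is $d$-acyclic. Hence, for every local coefficient system on $B\Diff(M)$, this map induces an isomorphism on homology in degrees at most $d$ and a surjection in degree $d+1$.
\end{thi}

This applies to $L\times\R^m$, for any closed connected analytic manifold $L$, as soon as $m\geq\dim L+2d+2$. It also shows that the Schur multiplier of the orientation-preserving subgroup of $\Diff^\omega(\R^n)$ is $\Z/2$ for $n\geq6$. We do not obtain an analytic form of Segal's theorem in all degrees, and the method says nothing about closed manifolds.

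\medskip

The proof rests on the fact that a free proper analytic action is determined by its quotient manifold, where analytic approximation is available. It has three steps.
\begin{enumerate}
\item Section~\ref{s-thin} recalls that open manifolds exhausted by handlebodies of small index are classified by their tangential homotopy type. In Section~\ref{s-aux} we attach to a group $\Pi$ a moduli space $\B(\Pi)$ of free proper analytic $\Pi$-actions with such a quotient. The classification shows that these spaces are connected. The space $\B(1)$ approximates the homotopy fibre in Theorem~\ref{th2}.
\item In Section~\ref{s-sch} we study finite families of analytic diffeomorphisms between two such manifolds which are in ping-pong position. We show that they form an acyclic semi-simplicial set: any cycle is coned off by adjoining new free generators.
\item In Section~\ref{s-hom} we deduce that the homology of $\B(\Pi)\times\B(\Pi)$ is a quotient of that of a semi-simplicial space with terms $\B(\Pi\times F_p)$, where $F_p$ is free of rank $p$. By induction on the degree, carried out for all products of free groups at once, the diagonal of $\B(\Pi)$ is then surjective on homology. This forces the homology to vanish.
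\end{enumerate}

Several ingredients are classical. The classification goes back to Mazur \cite{Maz} and Wall \cite{Wa}, and the ping-pong argument is Klein's combination theorem \cite{Mas}. Actions on acyclic complexes are used to study large transformation groups in \cite{Se,HM,FMN}. The use of tuples of automorphisms which are unique up to conjugacy is familiar from the theory of generic automorphisms \cite{HHLS}.

\section{Notation and recollections}

Manifolds are smooth, Hausdorff and second countable. They have no boundary, except for handlebodies and other closed domains. A \emph{bundle map} is a continuous map of vector bundles which is a linear isomorphism on each fibre, and $\Bun(\zeta,\xi)$ is the space of these. A \emph{tangential equivalence} is a bundle map covering a homotopy equivalence. Between bundle maps, $\simeq$ denotes homotopy through bundle maps.

\subsection{Analytic approximation}

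By theorems of Whitney and Grauert, every manifold has a compatible analytic structure, and analytic maps between analytic manifolds are dense among smooth maps for the strong topology (\cite{Gr}; see \cite[\S2.5 and \S4.7]{Hi2}). Diffeomorphisms form an open set for this topology. We use these facts in the following form.

\begin{itemize}
\item[(A)] \emph{Let $t:M\to M'$ be a smooth diffeomorphism of analytic manifolds whose graph misses a closed set $Z\subset M\times M'$. There is an analytic diffeomorphism $t'$ whose graph misses $Z$ and such that $Dt'\simeq Dt$.}
\end{itemize}

\subsection{Handlebodies}

A \emph{$k$-handlebody} is a compact manifold of dimension greater than $k$ which has a handle decomposition with all indices at most $k$. Its interior $P$ admits a \emph{contraction} $(\Sigma,\varphi)$. By this we mean a compact set $\Sigma\subset P$ which is a finite union of submanifolds of dimension at most $k$, together with a flow $\varphi$ on $P$, such that for every compact set $C$ and every neighbourhood $O$ of $\Sigma$ one has $\varphi_s(C)\subset O$ for all large $s$. One takes the descending flow of a Morse function, slowed down near the boundary, and the union of the descending manifolds.

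\begin{itemize}
\item[(E)] \emph{If $N$ is a $k$-handlebody and $M$ is a manifold, both of dimension $n$, the derivative $\Emb(N,M)\to\Bun(TN,TM)$ is $(n-2k-1)$-connected.}
\end{itemize}

Indeed, for immersions the derivative is a weak equivalence \cite{Hi1,Ph}. A generic $j$-parameter family of immersions is injective on $\Sigma$ if $j+2k<n$. It is then injective near $\Sigma$, and precomposition with the descending flow turns it into a family of embeddings.

\section{Thin manifolds}\label{s-thin}

The results of this section are variants of those of \cite{Maz,Wa}. We give proofs in the form that we need.

\begin{defi}
An $n$-manifold $M$ is \emph{$k$-thin} if every compact subset lies in the interior of an $n$-dimensional $k$-handlebody embedded in $M$. It is \emph{thin} if it is $k$-thin for some $k$ with $2k+2\leq n$.
\end{defi}

The interior of a $k$-handlebody is $k$-thin. A covering manifold of a $k$-thin manifold is $k$-thin, since a handle decomposition lifts to a locally finite one, and a compact set meets finitely many handles.

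\begin{pr}\label{p-uniq}
Let $M$ and $M'$ be thin $n$-manifolds with the homotopy type of finite complexes. Every tangential equivalence $f:TM\to TM'$ is homotopic to the derivative of a diffeomorphism.
\end{pr}

\begin{proof}
Both manifolds are $k$-thin for some $k$ with $2k+2\leq n$. Let $f'$ be a homotopy inverse of $f$. We construct exhaustions $(N_i)$ of $M$ and $(N'_i)$ of $M'$ by $k$-handlebodies, and embeddings
$$e_i:N_i\to\inte N'_i,\qquad e'_i:N'_i\to\inte N_{i+1},$$
such that $De_i\simeq f|_{N_i}$, $De'_i\simeq f'|_{N'_i}$, and $e'_ie_i$ and $e_{i+1}e'_i$ are the inclusions.

Fact (E) gives $e_1:N_1\to M'$. Given $e_i$, choose a large $N'_i$ around its image and, by (E), an embedding $e'_i:N'_i\to M$ with $De'_i\simeq f'|_{N'_i}$. By (E) again, $e'_ie_i$ is isotopic to the inclusion. After changing $e'_i$ by an ambient isotopy, it is the inclusion. The construction of $e_{i+1}$ is symmetric.

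The union of the $e_i$ is a diffeomorphism whose derivative is homotopic to $f$ over every compact set. It is homotopic to $f$ over $M$, because the identity of $M$ is homotopic to a map with relatively compact image.
\end{proof}

\begin{pr}\label{p-exist}
Let $\xi$ be a vector bundle of rank $m\geq 2k+1$ on a finite complex $K$ of dimension at most $k$. There are an $m$-dimensional $k$-handlebody $N$ and a tangential equivalence $TN\to\xi$.
\end{pr}

\begin{proof}
Start with one disc for each vertex, and add the cells of $K$ one at a time. Suppose that $N$ has been constructed for a subcomplex and that the next cell has dimension $j$. Since $j-1+k<m$, its attaching map can be represented by a map $S^{j-1}\to\partial N$. A trivialisation of $\xi$ over the cell covers this by a bundle map $T(D^j\times D^{m-j})|_{S^{j-1}}\to TN$. Since $j<m$, we may deform the latter so that it takes the inward normal of the handle to the outward normal of $N$, and preserves the tangent spaces of the boundaries. By (E), the resulting bundle map into $T\partial N$ is realised by an embedding $S^{j-1}\times D^{m-j}\to\partial N$. Attach a handle along this embedding.
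\end{proof}

\begin{cor}\label{c-split}
Let $M$ be a thin $n$-manifold with the homotopy type of a finite complex of dimension at most $k$, where $2k+2\leq n$. Then $M$ is diffeomorphic to $P\times\R$, where $P$ is the interior of a $k$-handlebody.
\end{cor}

\begin{proof}
The bundle $TM$ splits off a trivial line. Apply Proposition~\ref{p-exist} to a complement, then Proposition~\ref{p-uniq}.
\end{proof}

\section{The auxiliary spaces $\B(\Pi)$}\label{s-aux}

Fix a finite connected complex $K$ and a vector bundle $\xi$ of rank $n$ on $K$. Let $\Pi$ be a product of $r\geq0$ finitely generated free groups. Then $B\Pi$ is a finite complex of dimension at most $r$.

\begin{defi}
For an analytic $n$-manifold $X$ with a free proper analytic action of $\Pi$, let $\Str(X)$ be the space of $\Pi$-invariant tangential equivalences $TX\to\xi$. It is a union of path components of $\Bun(T(X/\Pi),\xi)$.

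Let $\G(\Pi)$ be the groupoid whose objects are those $X$ for which $X/\Pi$ is thin and $\Str(X)$ is nonempty. Its morphisms are the equivariant analytic diffeomorphisms, with the discrete topology. We put
$$\B(\Pi)=\underset{X\in\G(\Pi)}{\mathrm{hocolim}}\;\Str(X).$$
\end{defi}

\begin{lm}\label{l-lift}
Let $X,X'\in\G(\Pi)$, $\ell\in\Str(X)$ and $\ell'\in\Str(X')$. Then $X/\Pi$ and $X'/\Pi$ are homotopy equivalent to $K\times B\Pi$. Moreover, there is a tangential equivalence $f:T(X/\Pi)\to T(X'/\Pi)$ such that every diffeomorphism with derivative homotopic to $f$ lifts to an equivariant diffeomorphism $t:X\to X'$ for which $\ell'\circ Dt$ lies in the path component of $\ell$.
\end{lm}

\begin{proof}
Together with a classifying map, $\ell$ gives an equivariant map $X\to K\times E\Pi$, which is a homotopy equivalence of free $\Pi$-complexes. We obtain a tangential equivalence $T(X/\Pi)\to\xi\times B\Pi$, and similarly for $X'$. Let $f$ be the composite of the first with a homotopy inverse of the second. Up to homotopy, $f$ commutes with the maps to $B\Pi$, which gives the lift. It also commutes up to homotopy with the maps to $\xi$, which gives the last assertion.
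\end{proof}

\begin{cor}\label{c-conn}
If $2(\dim K+r)+2\leq n$, the space $\B(\Pi)$ is nonempty and path connected.
\end{cor}

\begin{proof}
Apply Proposition~\ref{p-exist} to $\xi\times B\Pi$, give the interior of the handlebody an analytic structure, and pass to the $\Pi$-covering. This is an object of $\G(\Pi)$. Connectedness follows from Lemma~\ref{l-lift}, Proposition~\ref{p-uniq} and (A).
\end{proof}

Now let $M$ and $k$ be as in Theorem~\ref{th2}. Choose $K$ of dimension at most $k$, a bundle $\xi$ on $K$, and a tangential equivalence $\ell_0:TM\to\xi$.

\begin{pr}\label{p-fibre}
The homotopy fibre of $B\Diff^\omega(M)\to B\Diff(M)$ admits an $(n-2k-1)$-connected map to $\B(1)$.
\end{pr}

\begin{proof}
Put $G=\Diff^\omega(M)$. The homotopy fibre is the homotopy quotient $\Diff(M)\hq G$. The groupoid $\G(1)$ is connected, so $\B(1)\simeq\Str(M)\hq G$. It suffices to show that the $G$-equivariant map
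$$\Diff(M)\to\Str(M),\qquad g\mapsto\ell_0\circ Dg,$$
is $(n-2k-1)$-connected. By Proposition~\ref{p-uniq} it is surjective on path components.

Write $M=N\cup(\partial N\times[0,\infty))$, where $N$ is a $k$-handlebody. The restriction $\Diff(M)\to\Emb(N,M)$ is a Serre fibration \cite{Pa}. Its fibre over the inclusion is contractible: translate a diffeomorphism which is the identity on $N$ along the collar, towards infinity. So the restriction is a weak equivalence onto a union of path components. We conclude by (E), since $\Bun(TN,TM)\simeq\Bun(TM,\xi)$.
\end{proof}

\section{Schottky systems between thin manifolds}\label{s-sch}

In this section $n\geq 2k+4$. The letters $M$ and $M'$ denote thin analytic $n$-manifolds with the homotopy type of finite connected complexes of dimension at most $k$.

\subsection{Halves}

\begin{defi}
A \emph{half} of $M$ is a closed subset $U$ such that $(M,U)$ is smoothly diffeomorphic to $(P\times\R,P\times[0,\infty))$, where $P$ is the interior of a $k$-handlebody. We write $U^c=M\smallsetminus\inte U$. This is again a half.
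\end{defi}

Halves exist by Corollary~\ref{c-split}.

\begin{lm}\label{l-half}
\begin{enumerate}
\item[(a)] Let $M=P\times\R$ as above, and let $(\Sigma,\varphi)$ be a contraction of $P$. Every neighbourhood of $\Sigma\times[1,\infty)$ contains a half.
\item[(b)] If $U$ is a half and $O$ is an open neighbourhood of $\partial U$, then $O\smallsetminus U$ contains a half.
\item[(c)] Given halves $U_1,\dots,U_m$, there are pairwise disjoint halves $V_i\subset U_i$.
\item[(d)] Given halves $V\subset M$ and $V'\subset M'$ and a tangential equivalence $f:TM\to TM'$, there is a smooth diffeomorphism $t$ with $t(V)=V'$ and $Dt\simeq f$.
\end{enumerate}
\end{lm}

\begin{proof}
(a) Choose a proper smooth function $\rho:P\to[1,\infty)$. The set $\{(x,s):s\geq\rho(x)\}$ is a half, and its intersection with each slab $P\times[m,m+1]$ is compact. Hence, if the smooth function $\mu$ is large enough on each interval $[m,m+1]$, the diffeomorphism $(x,s)\mapsto(\varphi_{\mu(s)}(x),s)$ carries this half into the given neighbourhood.

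(b) Write $(M,U)=(P\times\R,P\times[0,\infty))$. By Corollary~\ref{c-split} we have $P=P_0\times\R$, where $P_0$ is the interior of a $k$-handlebody. The open set $O\smallsetminus U$ contains the graph of a smooth negative function on $P$. After a shear and an exchange of the last two coordinates, we obtain an identification $M=(P_0\times\R)\times\R$ in which $O\smallsetminus U$ contains $P_0\times\{0\}\times\R$. Apply (a) to a contraction of $P_0\times\R$ whose compact set lies in $P_0\times\{0\}$.

(c) A product structure for $U_i$ gives a closed set $Z_i=\Sigma_i\times[1,\infty)\subset\inte U_i$, which is a finite union of submanifolds of dimension at most $k+1$. As $2(k+1)<n$, transversality gives diffeomorphisms $g_i$, close to the identity in the strong topology, such that the sets $g_i(Z_i)\subset\inte U_i$ are pairwise disjoint. Choose disjoint neighbourhoods of these closed sets inside the $U_i$ and apply (a).

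(d) Choose product structures $P\times\R$ and $P'\times\R$ for $V$ and $V'$. Since $k\leq n-2$, any two nowhere vanishing sections of a rank $n$ bundle on $P$ are homotopic. So $f\simeq f_0\times\mathrm{id}$ for a tangential equivalence $f_0:TP\to TP'$. The manifolds $P$ and $P'$ are thin, and Proposition~\ref{p-uniq} applies to $f_0$.
\end{proof}

\subsection{Combination}

Consider a sequence $\sigma=((t_0,U_0),\dots,(t_p,U_p))$, where each $t_i:M\to M'$ is an analytic diffeomorphism and each $U_i$ is a half of $M$. Put $U'_i=t_i(U_i^c)$. We call the $U_i$ and $U'_i$ the halves of $\sigma$. We have
\begin{equation}\label{e-pp}
t_i(\inte U_i)=M'\smallsetminus U'_i,\qquad t_i^{-1}(\inte U'_i)=M\smallsetminus U_i.
\end{equation}
Suppose that the halves of $\sigma$ are pairwise disjoint in $M\sqcup M'$. Define a partial self-map $T$ of $M\sqcup M'$ by $T=t_i$ on $\inte U_i$ and $T=t_i^{-1}$ on $\inte U'_i$. It is undefined exactly on
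$$Q=M\smallsetminus\bigcup_i\inte U_i\qquad\text{and}\qquad Q'=M'\smallsetminus\bigcup_i\inte U'_i.$$
The \emph{descent} of a point $x$ is the sequence $x,Tx,T^2x,\dots$, continued for as long as it is defined.

\begin{defi}
The sequence $\sigma$ is a \emph{Schottky system} if its halves are pairwise disjoint and every descent is finite.
\end{defi}

A nonempty subsequence of a Schottky system is a Schottky system, since an infinite descent for the subsequence would be one for $\sigma$.

Let $\Theta_p$ be the graph with two vertices and $p+1$ edges joining them, numbered $0,\dots,p$. Let $F_p$ be its fundamental group at the first vertex. Assigning $t_i$ to the $i$-th edge gives an action of $F_p$ on $M$, in which the free generators act by the $t_0^{-1}t_i$. Put $M_\sigma=M/F_p$. The quotient map extends to a map $\pi_\sigma:M\sqcup M'\to M_\sigma$ such that $\pi_\sigma t_i=\pi_\sigma$ for all $i$.

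\begin{pr}\label{p-comb}
Let $\sigma$ be a Schottky system.
\begin{enumerate}
\item[(a)] The action of $F_p$ on $M$ is free and proper. The map $\pi_\sigma$ identifies $M_\sigma$ with the union of $Q$ and $Q'$, glued along the maps $t_i:\partial U_i\to\partial U'_i$.
\item[(b)] The manifold $M_\sigma$ is $(k+1)$-thin, and therefore thin.
\end{enumerate}
\end{pr}

\begin{proof}
(a) The glued space is a topological $n$-manifold. We call the images of the $\partial U_i$ its \emph{walls}. It has a regular covering $\widetilde Q$ with group $F_p$, patterned on the universal covering of $\Theta_p$. This covering is a union of pieces $Q_w$, indexed by the words $w=(i_1,\dots,i_m)$ with no two consecutive letters equal. The piece $Q_w$ is a copy of $Q$ for $m$ even and of $Q'$ for $m$ odd. For $m>0$ it is attached to $Q_{(i_1,\dots,i_{m-1})}$ along its wall numbered $i_m$.

Define $\delta:\widetilde Q\to M$ on $Q_w$ by the alternating product $t_{i_1}^{-1}t_{i_2}t_{i_3}^{-1}\cdots$. This map is continuous and equivariant. By \eqref{e-pp}, it takes $Q_w$, with its attaching wall removed, bijectively onto the set of points whose descent uses the indices $i_1,\dots,i_m$ and then stops. As all descents are finite, $\delta$ is bijective. By invariance of domain it is a homeomorphism, which proves (a).

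(b) Denote the walls by $P_i$, and choose contractions $(\Sigma_i,\varphi^i)$ of them. Choose disjoint tubular neighbourhoods $P_i\times\R$ such that each $P_i\times[-1,1]$ is closed in $M_\sigma$. The complement of the walls is $A=\inte Q\sqcup\inte Q'$. Since $M$ and $M'$ are obtained from $Q$ and $Q'$ by adding external collars, $A$ is diffeomorphic to $M\sqcup M'$. So $A$ is $k$-thin, by Corollary~\ref{c-split}.

Let $C\subset M_\sigma$ be compact, and choose compact sets $C_i\subset P_i$ such that $C\cap(P_i\times[-1,1])\subset C_i\times[-1,1]$. The forward orbit of $C_i$ under $\varphi^i$ is relatively compact. By cutting off the generators of the flows $\varphi^i\times\mathrm{id}$ we therefore obtain a compactly supported flow $\psi$ on $M_\sigma$ such that, for $s\geq0$,
$$\psi_s(C)\subset C'\cup\bigcup_i\varphi^i_s(C_i)\times[-1,1].$$
Here $C'=(C\cup\operatorname{supp}\psi)\smallsetminus\bigcup_iP_i\times(-1,1)$ is a compact subset of $A$ which does not depend on $s$. Put $Z=\bigcup_i\Sigma_i\times[-1,1]$. It is enough to find a $(k+1)$-handlebody whose interior contains $C'\cup Z$, for this interior will contain $\psi_s(C)$ when $s$ is large.

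Choose a $k$-handlebody $N\subset A$ with $C'\subset\inte N$, and a compact $n$-dimensional submanifold $W\subset M_\sigma$ with $N\cup Z\subset\inte W$. Choose a self-indexing Morse function on the cobordism $W\smallsetminus\inte N$. Let $N'$ be the union of $N$ and the handles of index at most $k+1$. The points of $W$ whose descending trajectory never enters $\inte N'$ form a compact set $R$, disjoint from $N'$. It is the union of the ascending manifolds of the remaining critical points, and these have dimension at most $n-k-2$. By general position, some diffeomorphism $g$ close to the identity carries $C'\cup Z$ into $\inte W\smallsetminus R$. The descending flow, extended to $M_\sigma$, then carries $g(C'\cup Z)$ into $\inte N'$ in finite time. Pulling $N'$ back by these two diffeomorphisms gives the required handlebody.
\end{proof}

\subsection{The complex of Schottky systems}

We need to let the diffeomorphisms carry labels. Let $\Lambda$ be a set with a map $\lambda\mapsto t_\lambda$ to the set of analytic diffeomorphisms $M\to M'$. Let $S_p(\Lambda)$ be the set of sequences $((\lambda_i,U_i))_{0\leq i\leq p}$ such that $((t_{\lambda_i},U_i))_i$ is a Schottky system. Omitting terms makes $S_\bullet(\Lambda)$ a semi-simplicial set.

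\begin{pr}\label{p-acyc}
Suppose that there is a tangential equivalence $f:TM\to TM'$ such that every analytic diffeomorphism $t$ with $Dt\simeq f$ is of the form $t_\lambda$. Then $S_\bullet(\Lambda)$ has the homology of a point.
\end{pr}

\begin{proof}
Let $S'$ be a finite semi-simplicial subset, possibly empty. We show that its inclusion is null-homotopic on augmented chain complexes. Let $I$ consist of the vertices of $S'$ and one further symbol $\infty$. For each $v\in I$ we construct a new vertex $v^*$.

\smallskip\noindent\emph{Step 1: new halves.} For a vertex $v$ of $S'$, write $U_v$ and $U'_v$ for its halves. By Lemma~\ref{l-half}(b) there is a half $V_v$ which is disjoint from $U_v$, and from $U_w$ for each $w$ occurring with $v$ in a simplex of $S'$. Let $V_\infty$ be any half. By Lemma~\ref{l-half}(c) we may suppose that the $V_v$, for $v\in I$, are pairwise disjoint. Choose halves $V'_v\subset M'$ in the same way.

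By Lemma~\ref{l-half}(d), for each $v\in I$ there are smooth identifications
$$M=P_v\times\R=M',\qquad V_v=\{s\geq0\},\qquad V'_v=\{s\leq0\},$$
such that the resulting diffeomorphism $M\to M'$ has derivative homotopic to $f$. Here $s$ is the last coordinate, which depends on $v$. On the disjoint union of all the $V_v$ and $V'_v$, define the \emph{depth} $\eta=|s|$.

\smallskip\noindent\emph{Step 2: a bound for the old systems.} Let $\tau$ be a simplex of $S'$ or the empty sequence. In the second case let $\pi_\tau$ be the identity of $M\sqcup M'$. Call $v\in I$ \emph{compatible} with $\tau$ if $V_v$ and $V'_v$ miss the halves of $\tau$. In this case $\pi_\tau$ is proper on $V_v\sqcup V'_v$, by Proposition~\ref{p-comb}(a). There are finitely many pairs $(v,\tau)$. Hence there is a continuous function $h:M\sqcup M'\to[0,\infty)$ such that
\begin{equation}\label{e-h}
\eta(z)\leq h(y)
\end{equation}
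whenever $v$ is compatible with $\tau$, $z\in V_v\sqcup V'_v$ and $\pi_\tau(z)=\pi_\tau(y)$. Indeed, when $y$ ranges over a compact set, so do these points $z$.

\smallskip\noindent\emph{Step 3: new diffeomorphisms.} Fix $v\in I$ and use the coordinates of Step~1. Choose smooth functions $a,b\geq0$ on $P_v\times\R$ such that $a$ is nonincreasing in $s$, $b$ is nondecreasing in $s$, and
$$a>h+1\ \text{ on }\{s\leq0\}\subset M,\qquad b>h+1\ \text{ on }\{s\geq0\}\subset M'.$$
Such functions exist over compact subsets of $P_v$, and can be patched by a partition of unity on $P_v$. The maps
$$\alpha(x,s)=(x,s-a(x,s)),\qquad\beta(x,s)=(x,s+b(x,s))$$
are diffeomorphisms isotopic to the identity. The diffeomorphism $t=\beta^{-1}\alpha:M\to M'$ satisfies $Dt\simeq f$ and
\begin{equation}\label{e-fast}
\begin{aligned}
s(ty)&<-h(y)-1&&\text{for } y\in M,\ s(y)\leq0,\\
s(t^{-1}y)&>h(y)+1&&\text{for } y\in M',\ s(y)\geq0.
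\end{aligned}
\end{equation}
These inequalities say that the graph of $t$ misses a certain closed set. By (A), we may replace $t$ by an analytic diffeomorphism with the same properties. Choose $\lambda$ with $t_\lambda=t$, and put $v^*=(\lambda,V_v)$. The second half $t(V_v^c)$ of $v^*$ lies in $V'_v$.

\smallskip\noindent\emph{Step 4: new simplices.} Let $v_1,\dots,v_m\in I$ be distinct and compatible with $\tau$. We claim that $(\tau,v_1^*,\dots,v_m^*)$ is a simplex of $S_\bullet(\Lambda)$.

Its halves are pairwise disjoint. Suppose that it has an infinite descent. Since $\tau$ has none, infinitely many terms of this descent lie in the halves of the $v_j^*$. Let $z$ be such a term, lying in a half of $v^*$, and let $y=Tz$. By \eqref{e-pp}, the point $y$ is not in a half of $v^*$. As the descent continues, $y$ lies in one of the other halves, and so $y\notin V_v\sqcup V'_v$. Then \eqref{e-fast} gives $\eta(z)>h(y)+1$.

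Let $z'$ be the first term after $z$ which lies in a half of some $v_j^*$. The descent from $y$ to $z'$ uses only the maps of $\tau$, so $\pi_\tau(z')=\pi_\tau(y)$. By \eqref{e-h},
$$\eta(z')\leq h(y)<\eta(z)-1.$$
This cannot happen infinitely often, since $\eta\geq0$. The claim follows.

\smallskip\noindent\emph{Step 5: the homotopy.} If $(v_0,\dots,v_p)$ is a simplex of $S'$, each $v_j$ is compatible with each of its faces. By Step~4, the prism formula
$$(v_0,\dots,v_p)\mapsto\sum_{i=0}^p(-1)^i(v_0,\dots,v_i,v_i^*,\dots,v_p^*)$$
defines a chain homotopy from the inclusion to the chain map $(v_0,\dots,v_p)\mapsto(v_0^*,\dots,v_p^*)$. By Step~4 with $\tau$ empty, the formula
$$(v_0,\dots,v_p)\mapsto(\infty^*,v_0^*,\dots,v_p^*)$$
defines a null-homotopy of the latter on augmented chains.
\end{proof}

\section{Homological behaviour of the spaces $\B(\Pi)$}\label{s-hom}

We return to the notation of Section~\ref{s-aux}. Put $k=\dim K+r$, and assume until Theorem~\ref{t-main} that $n\geq2k+4$. By Lemma~\ref{l-lift}, Section~\ref{s-sch} applies to $M=X/\Pi$ and $M'=X'/\Pi$ for all $X,X'\in\G(\Pi)$.

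A sequence $\mathbf t=(t_0,\dots,t_p)$ of equivariant analytic diffeomorphisms $X\to X'$ defines an action of $\Pi\times F_p$ on $X$. Call $\mathbf t$ \emph{good} if this action is free and proper with thin quotient. Omitting a term amounts to passing to the fundamental group of a subgraph of $\Theta_p$, and hence to a covering of the quotient. So nonempty subsequences of good sequences are good. Put
$$\Str(\mathbf t)=\{(\ell,\ell')\in\Str(X)\times\Str(X'):\ \ell'\circ Dt_i=\ell\ \text{ for all }i\}$$
and
$$\mathcal Y_p=\underset{(X,X')\in\G(\Pi)^2}{\mathrm{hocolim}}\ \coprod_{\mathbf t\ \mathrm{good}}\Str(\mathbf t).$$
Then $\mathcal Y_\bullet$ is a semi-simplicial space, with an augmentation
$$\varepsilon:|\mathcal Y_\bullet|\to\B(\Pi)\times\B(\Pi).$$

\begin{lm}\label{l-terms}
There are weak equivalences $\mathcal Y_p\simeq\B(\Pi\times F_p)$. The two components $\mathcal Y_0\to\B(\Pi)$ of the augmentation are homotopic.
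\end{lm}

\begin{proof}
The space $\Str(\mathbf t)$ is the space of $(\Pi\times F_p)$-invariant tangential equivalences $TX\to\xi$. Consider the groupoid of triples $(X,X',\mathbf t)$ with $\mathbf t$ good and $\Str(\mathbf t)$ nonempty. The functor sending a triple to $X$, with its action of $\Pi\times F_p$, is an equivalence onto $\G(\Pi\times F_p)$. An inverse takes $X'=X$ and $t_0=\mathrm{id}$, and lets $t_1,\dots,t_p$ be the generators of $F_p$; here $X/\Pi$ is thin because it covers a thin manifold. This proves the first assertion. For the second, $t_0$ is a natural isomorphism from $(X,\ell)$ to $(X',\ell')$.
\end{proof}

\begin{pr}\label{p-surj}
The map $\varepsilon$ is surjective on homology.
\end{pr}

\begin{proof}
Fix $X$ and $X'$. Let $Z_p(X,X')$ be the disjoint union of the spaces $\Str(\mathbf t)$, indexed by the sequences $((t_i,U_i))_{0\leq i\leq p}$ with the following property: each $t_i:X\to X'$ is an equivariant analytic diffeomorphism, each $U_i$ is a half of $M$, and the induced maps $\bar t_i:M\to M'$ form with the $U_i$ a Schottky system $\sigma$. By Proposition~\ref{p-comb}, each such $\mathbf t$ is good. Forgetting the halves gives a factorisation
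$$\underset{(X,X')}{\mathrm{hocolim}}\ |Z_\bullet(X,X')|\to|\mathcal Y_\bullet|\xrightarrow{\varepsilon}\B(\Pi)\times\B(\Pi).$$
It is therefore enough to prove that each map
\begin{equation}\label{e-aug}
|Z_\bullet(X,X')|\to\Str(X)\times\Str(X')
\end{equation}
is a homology isomorphism.

Let $\widehat\Str(\mathbf t)$ be the space of tuples $(\ell,\ell',\gamma_0,\dots,\gamma_p)$, where $\ell\in\Str(X)$, $\ell'\in\Str(X')$, and $\gamma_i$ is a path in $\Str(X)$ from $\ell$ to $\ell'\circ Dt_i$. We claim that the inclusion $\Str(\mathbf t)\to\widehat\Str(\mathbf t)$ given by constant paths is a weak equivalence.

Let $\widehat M$ be obtained from $M\sqcup M'$ by attaching the mapping cylinders of the $\bar t_i$. Then $\widehat M=M\times_{F_p}\widetilde\Theta_p$, where $\widetilde\Theta_p$ is the universal covering tree. Since $F_p$ acts freely and properly on $M$, the projection $\widehat M\to M_\sigma$ is a homotopy equivalence. If $\widehat T$ denotes the pullback of $TM_\sigma$, it follows that
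$$\Bun(TM_\sigma,\xi)\to\Bun(\widehat T,\xi)$$
is a weak equivalence. Our inclusion is the restriction of this map to the path components on which the induced bundle map $TX\to\xi$ is a tangential equivalence. This proves the claim.

These inclusions commute with the face maps and the augmentation. So in \eqref{e-aug} we may replace $Z_\bullet$ by the semi-simplicial space $\widehat Z_\bullet$ formed from the spaces $\widehat\Str(\mathbf t)$. Pass to singular complexes, and fix a $q$-simplex $(\ell,\ell'):\Delta^q\to\Str(X)\times\Str(X')$. The part of $\mathrm{Sing}_q\widehat Z_\bullet$ lying over it is $S_\bullet(\Lambda)$, where $\Lambda$ is the set of pairs $(t,\gamma)$ consisting of an equivariant analytic diffeomorphism $t:X\to X'$ and a homotopy $\gamma:\Delta^q\times[0,1]\to\Str(X)$ from $\ell$ to $\ell'\circ Dt$.

As $\Delta^q$ is contractible, Lemma~\ref{l-lift} shows that the map $(t,\gamma)\mapsto\bar t$ satisfies the hypothesis of Proposition~\ref{p-acyc}. Hence $S_\bullet(\Lambda)$ has the homology of a point. Filtering the double complex of singular chains of $\widehat Z_\bullet$ by $q$, we conclude that \eqref{e-aug} is a homology isomorphism.
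\end{proof}

\begin{thm}\label{t-main}
Let $\Pi$ be a product of $r$ finitely generated free groups, and let $d\geq0$ satisfy $2(\dim K+r+d)+2\leq n$. Then $\B(\Pi)$ is $d$-acyclic.
\end{thm}

\begin{proof}
We use induction on $d$, for all $r$ and $\Pi$ simultaneously. The case $d=0$ is Corollary~\ref{c-conn}. Let $d\geq1$, so that $n\geq2k+4$. By the induction hypothesis, $\B(\Pi)$ and all the spaces $\B(\Pi\times F_p)$ are $(d-1)$-acyclic. Consider the spectral sequence
$$E^1_{p,q}=H_q(\mathcal Y_p)\ \Longrightarrow\ H_{p+q}(|\mathcal Y_\bullet|).$$
By Lemma~\ref{l-terms}, we have $E^1_{p,q}=0$ for $0<q<d$. The row $q=0$ is $\Z$ in each degree, with differentials alternately zero and the identity, so $E^2_{p,0}=0$ for $p>0$. Therefore $H_d(\mathcal Y_0)\to H_d(|\mathcal Y_\bullet|)$ is surjective. By Proposition~\ref{p-surj}, so is
$$H_d(\mathcal Y_0)\to H_d(\B(\Pi)\times\B(\Pi)).$$

By the second assertion of Lemma~\ref{l-terms}, the two projections $H_d(\B(\Pi)\times\B(\Pi))\to H_d(\B(\Pi))$ are thus equal. For $c\in H_d(\B(\Pi))$, they send $c\times[\mathrm{pt}]$ to $c$ and to $0$. Hence $c=0$.
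\end{proof}

\begin{proof}[Proof of Theorems~\ref{th1} and~\ref{th2}]
Under the hypotheses of Theorem~\ref{th2}, the space $\B(1)$ is $d$-acyclic by Theorem~\ref{t-main}. Since $n-2k-1\geq d+1$, Proposition~\ref{p-fibre} shows that the homotopy fibre of $B\Diff^\omega(M)\to B\Diff(M)$ is $d$-acyclic. The assertions on homology follow from the Serre spectral sequence. Taking $M=\R^n$ and $k=0$ gives Theorem~\ref{th1}, since the equivalences $O(n)\to\Diff(\R^n)$ commute with stabilisation.
\end{proof}

\begin{rem}
Analyticity was used only through (A) and the existence of analytic structures. The same proof therefore gives Theorem~\ref{th2} for the discrete group of smooth diffeomorphisms. For $\R^n$ this recovers part of the range due to Segal and Haefliger. Comparing the two statements, we see that under the hypotheses of Theorem~\ref{th2} the inclusion of $\Diff^\omega(M)$ in the discrete group of smooth diffeomorphisms induces an isomorphism on integral homology in degrees at most $d$.
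\end{rem}

\end{document}
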